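\documentclass{article}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\cA}{{\cal A}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cS}{{\cal S}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\begin{document}
\title{Chromatic number of almost bipartite graphs: the thresholds in the
Erd\H{o}s--Hajnal--Szemer\'edi problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Erd\H{o}s, Hajnal and Szemer\'edi asked how slowly a function $f$ can grow if some graph of
infinite chromatic number has all its $n$-vertex subgraphs within $f(n)$ edge deletions of being
bipartite. We show that $f(n)=\sqrt n$ is too slow, and so is $n^{1-\varepsilon}$ for every
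$\varepsilon>0$, which is best possible. Moreover, we prove that the threshold for forcing
$3$-colorability has order exactly $\log n$, and that for every $k\ge 4$ the threshold for forcing
$k$-colorability is $n^{(k-3)/(k-2)}$, up to a factor of order $\log n$.
\end{abstract}

\section{Introduction}

A graph can have large chromatic number even though each of its subgraphs is very close to being
bipartite. The quantitative study of this phenomenon goes back to a 1982 paper of Erd\H{o}s, Hajnal
and Szemer\'edi~\cite{ehs}. Their question is most easily phrased in the following terms.

For a finite graph $H$, let $\beta(H)$ be the least number of edges whose deletion makes $H$
bipartite. A \emph{labeling} of $H$ is a function $\sigma:V(H)\to\{0,1\}$, and an edge is
\emph{bad} for $\sigma$ if its ends have the same label. Thus $\beta(H)$ is the minimum number of
bad edges, and labelings that attain it are \emph{optimal}. For a non-negative function $f$, a
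(possibly infinite) graph is \emph{$f(n)$-almost bipartite} if $\beta(H)\le f(n)$ for each of its
finite subgraphs $H$ with $n\ge 3$ vertices. The \emph{odd girth} of a graph is the length of its
shortest odd cycle. Logarithms are binary unless a base is shown.

Erd\H{o}s, Hajnal and Szemer\'edi asked whether for every $f$ tending to infinity, some
$f(n)$-almost bipartite graph has infinite chromatic number. R\"odl~\cite{rodl} found such graphs
for $f(n)=\varepsilon n$. Lov\'asz (see~\cite{ehs}) gave $O(n^{(k-2)/(k-1)})$-almost bipartite
graphs of arbitrarily large odd girth that are not $k$-colorable. The question is Problem 74 in the
collection~\cite{bloom}, where the case $f(n)=\sqrt n$ is singled out.

A negative answer for slowly growing functions, found by an AI system, was announced in 2026
(see~\cite{bloom}): there is a function $f\to\infty$ for which all $f(n)$-almost bipartite graphs
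are $3$-colorable. To our knowledge, that argument reaches functions of order about
$\log n/\log\log n$, and we know of no earlier bound on the chromatic number when $f$ is a positive
power of $n$. In this paper, we locate the threshold for every number of colors.

One of our constructions uses a tool from the theory of $3$-coloring of graphs on surfaces. Given a proper coloring
$\psi$ by the elements of $\mathbb{Z}_3$ and an edge $uv$, let $\delta(u,v)\in\{1,-1\}$ be
congruent to $\psi(v)-\psi(u)$. For a walk $W$, let $\delta(W)$ be the sum of these values over
its steps. If $W$ is closed, then $\delta(W)/3$ is an integer, the \emph{winding number} of $\psi$
on $W$. Since $\delta(W)$ has the parity of the length of $W$, the following holds.

\begin{observation}\label{obs-wind}
A $3$-coloring has winding number zero on every $4$-cycle, and non-zero winding number on every
odd cycle.
\end{observation}

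Hence, the winding number is the same at both ends of a quadrangulated cylinder. Dvo\v{r}\'ak and
Lidick\'y~\cite{dl} analyzed such cylinders by combining this constraint with a converse: unless
short cycles prevent it, a homomorphism to a cycle can be rotated on the way from one end to the
other. We use the constraint. It survives even if the cross-sections of the
cylinder grow exponentially, and this yields non-$3$-colorable graphs that are much closer to
bipartite than those of Lov\'asz. A similar rotation lets us merge two different labelings into one
coloring. The two resulting bounds agree up to a constant factor.

\begin{theorem}\label{thm-three}
The following claims hold.
\begin{enumerate}[(a)]
\item For each odd $q\ge 3$, every $\frac{\log n}{100q}$-almost bipartite graph has a homomorphism
to the $q$-cycle. In particular, every $\frac{\log n}{300}$-almost bipartite graph is
$3$-colorable.
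\item There are finite $(5\log n)$-almost bipartite graphs of arbitrarily large odd girth that are
not $3$-colorable.
\end{enumerate}
\end{theorem}

For more colors, the cross-sections become spheres, and the threshold becomes polynomial.

\begin{theorem}\label{thm-main}
For every integer $k\ge 4$, there exist $c,C>0$ such that the following claims hold with
$\alpha=\frac{k-3}{k-2}$.
\begin{enumerate}[(a)]
\item Every $(cn^{\alpha}/\log n)$-almost bipartite graph is $k$-colorable.
\item There are finite $Cn^{\alpha}$-almost bipartite graphs of arbitrarily large odd girth that
are not $k$-colorable.
\end{enumerate}
\end{theorem}

The odd girth condition in (b) excludes trivial examples such as $K_{k+1}$. It implies that no
function $f$ with $f(n)\ge Cn^\alpha$ for all large $n$ forces $k$-colorability, whatever its
initial values are. The exponent is therefore exact. We do not know whether the factor $\log n$ in
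Theorem~\ref{thm-main}(a) is needed. For the original question, we obtain the following answer.

\begin{corollary}\label{cor-ehs}
Let $f$ be a non-negative function.
\begin{enumerate}[(a)]
\item If $f(n)=O(n^\gamma)$ with $0<\gamma<1$, then every $f(n)$-almost bipartite graph becomes
$\bigl(\lfloor\frac{1}{1-\gamma}\rfloor+3\bigr)$-colorable after deleting a set of vertices whose
size is bounded in terms of $f$. In particular, its chromatic number is bounded.
\item If $f(n)\ge n^{1-o(1)}$, then some $f(n)$-almost bipartite graph has infinite chromatic
number.
\end{enumerate}
\end{corollary}

For example, a $\sqrt n$-almost bipartite graph is $5$-colorable apart from boundedly many
vertices. Part (b) of the corollary also follows from the examples of Lov\'asz, and we include it
to show that (a) covers all possible exponents.

Section~\ref{sec-cyl} contains the constructions. In Section~\ref{sec-hom}, we bound $\beta$ in
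graphs of small radius and use the bound to find homomorphisms to odd cycles. Colorings by four or
more colors are obtained in Section~\ref{sec-more}, and the results stated above are derived in
Section~\ref{sec-main}.

\section{Expanding cylinders}\label{sec-cyl}

Our first examples are non-bipartite quadrangulations of the projective plane. Youngs~\cite{youngs}
proved that no such graph is $3$-colorable; the point here is the choice of the quadrangulation.

\begin{lemma}\label{lemma-ex3}
For every even $g\ge 4$, there exists a finite $(5\log n)$-almost bipartite graph of odd girth at
least $g$ that is not $3$-colorable.
\end{lemma}
\begin{proof}
Let $J=2^g$. Start with a cycle $Q_0=v_0v_1\ldots v_{2g-1}$ and its $g$ \emph{chords}
$v_iv_{i+g}$, with indices modulo $2g$. For $1\le j\le J$, join the ends of each edge $e$ of
$Q_{j-1}$ by a new path of length three, whose edges are the \emph{children} of $e$, and let $Q_j$
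be the cycle formed by these paths. For $J<j\le 2J$, let $Q_j$ be a new copy of $Q_{j-1}$, join
each vertex of $Q_{j-1}$ to its copy, and let the copy of an edge be its only child. Finally, add
a vertex $a$ adjacent to every second vertex of $Q_{2J}$. Let $G$ be the resulting graph. It
becomes bipartite when the chords are deleted.

Suppose that $G$ has a $3$-coloring. Observation~\ref{obs-wind}, applied to the $4$-cycles around
$a$ and to those between consecutive cycles $Q_j$, gives
$0=\delta(Q_{2J})=\ldots=\delta(Q_0)$. Let $P=v_0\ldots v_g$ and $P'=v_g\ldots v_{2g}$, and let $K$
be the odd cycle formed by $P$ and the chord $v_gv_0$. Summing over the $4$-cycles
$v_iv_{i+1}v_{i+g+1}v_{i+g}$ for $0\le i<g$, we get $\delta(P')=\delta(P)+2\delta(v_g,v_0)$. Hence
$\delta(Q_0)=2\delta(K)\neq 0$, a contradiction.

Define a random set $X$ of edges as follows. Choose $i\in\{0,\ldots,g-1\}$ uniformly. Starting from
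each of the edges $v_iv_{i+1}$ and $v_{i+g}v_{i+g+1}$, repeatedly pass to a uniformly random child,
and put all visited edges into $X$. The cycle space of $G-a$ is generated by $K$ and the
$4$-cycles of $G-a$ used above. The set $X$ contains one edge of $K$ and zero or two edges of each
of these $4$-cycles. Consequently, $X$ meets every odd cycle of $G-a$. Distinct values of $i$ give
disjoint sets, and so these cycles have length at least $g$. An odd cycle through $a$ contains a
chord, and thus its length is at least $J\ge g$.

Let $H\subseteq G$ have $n\ge 3$ vertices. If $n\ge J$, then $\beta(H)\le g\le \log n$. Otherwise,
$H$ is disjoint from one of $Q_{J+1},\ldots,Q_{2J}$. Hence, a component of $H$ containing $a$
contains no chord, and $H-X$ is bipartite. Let $m=\lceil 2\log_3 n\rceil\le J$. The set $X$ has
$2m$ edges in $Q_0\cup\ldots\cup Q_{m-1}$, and it contains any other edge with probability at most
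$3^{-m}\le n^{-2}$. Taking the expectation, $\beta(H)\le 2m+1\le 4\log_3n+3\le 5\log n$.
\end{proof}

In higher dimensions, we use a generalized Mycielski construction over a Borsuk graph, with each
layer twice as fine as the preceding one. The role of Observation~\ref{obs-wind} is played by the
Lyusternik--Shnirel'man theorem (see~\cite{matousek}): if the sphere $S^m$ is covered by $m+1$
closed sets, then one of them contains two antipodal points.

\begin{lemma}\label{lemma-exd}
For every integer $d\ge 2$, there exists $C$ such that for every $g\ge 3$, some finite
$Cn^{1-1/d}$-almost bipartite graph of odd girth at least $g$ is not $(d+2)$-colorable.
\end{lemma}
\begin{proof}
For $j\ge 1$, let $\varepsilon_j=2^{-j}/g$, and let $L_j$ be a maximal subset of the unit sphere
$S^d$ whose points are pairwise at Euclidean distance at least $\varepsilon_j$. We treat the sets
$L_j$ as disjoint. Choose an odd integer $J\ge\max(g,|L_1|^4)$. The graph $G$ has vertex set
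$L_1\cup\ldots\cup L_J\cup\{a\}$. A vertex of $L_j$ has \emph{level} $j$, and $a$ has level $J+1$.
The vertex $a$ is adjacent to all of $L_J$. Vertices $u\in L_j$ and $v\in L_{j'}$ with $j'=j+1\le J$
or $j=j'=1$ are adjacent if $|u+v|\le 2\varepsilon_j$. There are no other edges.

Every odd cycle contains an edge inside $L_1$, so if it passes through $a$, then its length is at
least $J$. If an odd cycle $u_0u_1\ldots u_\ell$ with $u_\ell=u_0$ avoids $a$, then the points
$(-1)^iu_i$ lead from $u_0$ to $-u_0$ in steps of length at most $1/g$. Hence, the odd girth is at
least $g$.

Let $\Sigma$ be obtained from $S^d\times[-J,J+1]$ by collapsing each of the two ends to a point,
called a pole. Then $\Sigma$ is a $(d+1)$-sphere with antipodal map $(x,s)\mapsto(-x,1-s)$. Let
$h(j)=j$ for even $j$ and $h(j)=1-j$ for odd $j$. For $v\in L_j$, let $K_v$ be the set of points of
$\Sigma$ represented by pairs $(x,s)$ with $|x-v|\le\varepsilon_j$ and $|s-h(j)|\le 1$. Let $K_a$
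consist of the points with $s\ge J$, that is, with $|s-h(J+1)|\le 1$. These closed sets cover
$\Sigma$.

Suppose that a point of $K_u$ is antipodal to a point of $K_v$, and let $j$ and $j'$ be the levels
of $u$ and $v$. Then $|h(j)+h(j')-1|\le 2$, and so $h(j)+h(j')\in\{0,2\}$. This means that
$|j-j'|=1$ or $j=j'=1$. If $a\in\{u,v\}$, then $uv\in E(G)$. Otherwise the two points are not
poles, since the pole $s=J+1$ belongs only to $K_a$. Thus
$|u+v|\le\varepsilon_j+\varepsilon_{j'}$, and again $uv\in E(G)$. Taking the unions of the sets
$K_v$ over color classes, we see from the Lyusternik--Shnirel'man theorem that $G$ is not
$(d+2)$-colorable.

Let $H\subseteq G$ have $n$ vertices. If $n\ge J$, then $\beta(H)\le|L_1|^2\le\sqrt n$. Otherwise
$H$ misses one of $L_1,\ldots,L_J$, so a component of $H$ containing $a$ is bipartite, and we can
assume that $a\notin V(H)$. By a volume argument, there exists $A$ depending only on $d$ such that
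$|L_j|\le A\varepsilon_j^{-d}$ and $G-a$ has maximum degree at most $A$. Label the vertices by
their side of a uniformly random hyperplane through the origin. An edge $uv$ whose lower level is
$j$ is bad when the hyperplane separates $u$ from $-v$, which has probability at most
$|u+v|/2\le\varepsilon_j$. Therefore,
$$\beta(H)\le \sum_{j:\,\varepsilon_j\ge n^{-1/d}}A^2\varepsilon_j^{1-d}
+\sum_{j:\,\varepsilon_j<n^{-1/d}}An\varepsilon_j\le (2A^2+2A)\,n^{1-1/d},$$
since both sums are geometric.
\end{proof}

\section{Homomorphisms to odd cycles}\label{sec-hom}

All graphs in this and the next section are finite. For $U\subseteq V(G)$, let $N_R(U)$ be the set
of vertices at distance at most $R$ from $U$. A \emph{ball} of radius $R$ is a set $N_R(\{v\})$.

Our first goal is to show that if $V(G)=N_R(U)$, then $\beta(G)$ is already attained by a subgraph
with $|U|2^{O(\beta(G)+R)}$ vertices. We need a counting lemma, similar to the trade-offs between
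hops and congestion in~\cite{kkp}. Given $p:V(F)\to\mathbb{Z}$, an edge $uv$ of $F$
\emph{crosses} a real number if this number lies strictly between $p(u)$ and $p(v)$.

\begin{lemma}\label{lemma-kraft}
Let $F$ be a rooted forest of depth at most $R$ with set of roots $U$, and let
$p:V(F)\to\mathbb{Z}$. Suppose that each of $N$ non-integer real numbers is crossed by at most $w$
edges, and that any two of them are separated by a value of $p$. Then $N\le(|U|+1)3^R2^w$.
\end{lemma}
\begin{proof}
Let $P_j$ be the set of values of $p$ on vertices of depth at most $j$, and call the components of
$\mathbb{R}\setminus P_j$ the \emph{$j$-intervals}. For $j\ge 1$ and $x\in P_j\setminus P_{j-1}$,
choose a vertex of depth $j$ with value $x$, and let $e_x$ be the edge to its parent. For a
$j$-interval $I$, let $w_j(I)$ be the number of $x\in P_j\setminus P_0$ such that $e_x$ crosses the
points of $I$ (it crosses all of them or none). Let $\Phi_j=\sum_I2^{-w_j(I)}$, the sum being over
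the $j$-intervals. Clearly $\Phi_0\le|U|+1$.

Suppose that $P_j$ splits a $(j-1)$-interval $I$ into $I_0,\ldots,I_m$, in this order. Let $a_i$ be
the number of $x\in P_j\cap I$ such that $e_x$ crosses $I_i$; then
$w_j(I_i)\ge w_{j-1}(I)+a_i$. If $x\in P_j$ lies between $I_i$ and $I_{i'}$, then $e_x$ crosses one
of them, because the value of its other end is outside of $I$. Hence $|i-i'|\le a_i+a_{i'}$, and so
for each $a\ge 0$, at most $2a+1$ indices satisfy $a_i\le a$. It follows that
$$\sum_i2^{-a_i}=\sum_{a\ge 0}|\{i:a_i\le a\}|\,2^{-a-1}\le\sum_{a\ge0}(2a+1)2^{-a-1}=3.$$
Thus $\Phi_j\le 3\Phi_{j-1}$. The $N$ given numbers lie in distinct $R$-intervals, and so
$N2^{-w}\le\Phi_R\le(|U|+1)3^R$.
\end{proof}

The next proof compares optimal labelings by means of minimum cuts, as in the iterative compression
method of Reed, Smith and Vetta~\cite{rsv}.

\begin{lemma}\label{lemma-witness}
Let $G$ be a graph with $b=\beta(G)\ge 1$, and suppose that $V(G)=N_R(U)$ for an integer $R\ge 0$.
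Then $G$ has a subgraph $H$ with $\beta(H)=b$ and $|V(H)|\le|U|2^{7b+3R}$.
\end{lemma}
\begin{proof}
Let $F$ be a spanning forest of $G$ of depth at most $R$ rooted in $U$. Let
$M\subseteq E(G)\setminus E(F)$ be minimal such that $G_1=F+M$ satisfies $\beta(G_1)=b$. By
minimality, each $e\in M$ is bad for some optimal labeling $\sigma_e$ of $G_1$. Fix an optimal
labeling $\sigma$ of $G_1$, let $X$ be the set of its bad edges, and let $T$ be the set of their
ends; we have $|T|\le 2b$.

For $A\subseteq V(G)$, let $\partial A$ be the set of edges of $G_1-X$ with exactly one end in $A$.
If we switch the labels of $\sigma$ on $A$, then the bad edges outside of $X$ are exactly those of
$\partial A$, while the bad edges in $X$ depend only on $A\cap T$. For $e\in M\setminus X$, let
$A_e$ be the set on which $\sigma_e$ differs from $\sigma$. Then $e\in\partial A_e$ and
$|\partial A_e|\le b$, and $A_e$ minimizes $|\partial A|$ subject to $A\cap T=A_e\cap T$.

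Fix one of the at most $4^b$ sets $T'$ of the form $A_e\cap T$, and let $\cA$ be the family of sets
minimizing $|\partial A|$ subject to $A\cap T=T'$. By submodularity, $\cA$ is closed under unions
and intersections. Let $A_1\subsetneq\ldots\subsetneq A_N$ be a maximal chain in $\cA$. Every
$A\in\cA$ satisfies $A_1\subseteq A\subseteq A_N$. Moreover, $A$ does not split any of the sets
$A_{i+1}\setminus A_i$, as otherwise $A_i\cup(A\cap A_{i+1})$ could be added to the chain. Hence
$\partial A\subseteq\partial A_1\cup\ldots\cup\partial A_N$, and at most $bN$ edges
$e\in M\setminus X$ satisfy $A_e\cap T=T'$.

Let $p(v)$ be the number of indices $i$ with $v\notin A_i$. Then $p$ attains all of the values
$1,\ldots,N-1$, and every edge of $F$ crossing $i-\frac12$ belongs to $\partial A_i\cup X$. By
Lemma~\ref{lemma-kraft}, $N\le 2|U|3^R4^b$. Summing over $T'$ and accounting for $X$, we get
$|M|\le 3b|U|16^b3^R$.

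Let $H$ consist of $M$ and the paths of $F$ from the ends of the edges of $M$ to their roots. The
graph $G_1$ arises from $H$ by repeatedly adding vertices of degree at most one, and so
$\beta(H)=b$. Since $6b\le 8^b$ and $R+1\le 2^R$, we have
$|V(H)|\le 2(R+1)|M|\le|U|2^{7b+3R}$.
\end{proof}

We now repair a labeling recursively. A wide neighborhood of its bad edges has a labeling with at
most half as many bad edges, and we pass from one labeling to the other by rotating an edge around
the target cycle. To our knowledge, joining colorings across distance layers around a small set of
edges is also the basis of the 2026 result mentioned in the introduction. Let $C_q$ be the cycle on
$\mathbb{Z}_q$ in which $i$ is adjacent to $i+1$; we regard the labels $0$ and $1$ as its vertices.

\begin{lemma}\label{lemma-hom}
Let $q\ge 3$ be odd, let $G$ be a $\frac{\log n}{100q}$-almost bipartite graph, and let $\sigma$ be
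a labeling of $G$ with $t$ bad edges. Then there exists a homomorphism $\varphi$ from $G$ to $C_q$
that agrees with $\sigma$ outside of a union of at most $4t$ balls, whose radii sum to at most
$8qt$.
\end{lemma}
\begin{proof}
We use induction on $t$. For $t=0$, take $\varphi=\sigma$. Suppose that $t\ge 1$, let $U$ be the
set of ends of the bad edges, let $R=13qt$, and let $G'=G[N_R(U)]$. If $b=\beta(G')$ is positive,
then Lemma~\ref{lemma-witness} and the inequality $\log|U|\le\log(2t)\le t$ give
$$100q\,b\le t+7b+39qt.$$
Hence, in any case, $b\le t/2$.

Apply the induction hypothesis to an optimal labeling $\sigma'$ of $G'$. We obtain a homomorphism
$\varphi'$ from $G'$ to $C_q$ such that the set $Z\subseteq V(G')$ on which $\varphi'$ differs from
$\sigma'$ is covered by at most $2t$ balls, with radii $\rho_1,\rho_2,\ldots$ summing to at most
$4qt$. The balls of $G$ with the same centers and radii cover $Z$ as well. From now on, distances
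are measured in $G$.

Let $S$ be the smallest set that contains $U$ and every vertex of $Z$ at distance at most $q+1$
from $S$. Each vertex of $S\setminus U$ is reached from $U$ by a sequence of vertices of $Z$, in
jumps of length at most $q+1$. Whenever the sequence enters one of the balls, we can skip to its
last term in that ball. This shows that the vertex is at distance at most
$$\sum_i(2\rho_i+q+1)\le 8qt+2t(q+1)\le 11qt$$
from $U$. Consequently, $N_{q+1}(S)\subseteq V(G')$.

Let $\lambda(v)=\dist(v,S)$ and $A=\{v:1\le\lambda(v)\le q+1\}$. The set $A$ is disjoint from
$U\cup Z$. Thus $\varphi'=\sigma'$ on $A$, and no edge of $G[A]$ is bad for $\sigma$ or for
$\sigma'$. It follows that $A'=\{v\in A:\sigma(v)\neq\sigma'(v)\}$ is a union of components of
$G[A]$. Define $\varphi$ as follows.
\begin{itemize}
\item For $v\in S$, let $\varphi(v)=\varphi'(v)$.
\item For $v\in A'$, take the integer in $\{\lambda(v)-1,\lambda(v)\}$ that has the same parity as
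$\sigma'(v)$, and let $\varphi(v)$ be its residue modulo $q$.
\item For all other vertices, let $\varphi(v)=\sigma(v)$.
\end{itemize}
We have $\varphi(v)=\varphi'(v)$ whenever $\lambda(v)\le 1$. Since $q$ is odd, we also have
$\varphi(v)=\sigma(v)$ whenever $\lambda(v)\ge q+1$. Hence, $\varphi$ agrees with $\varphi'$ on
each edge meeting $S$. On an edge inside $A'$, the two chosen integers have opposite parities and
differ by at most two, and thus by exactly one. On each remaining edge, $\varphi$ agrees with
$\sigma$, and this edge is not bad. Therefore, $\varphi$ is a homomorphism.

Finally, $\varphi=\sigma$ outside of $N_q(S)$. This set is covered by the balls of radius $q$
around the vertices of $U$, together with the balls covering $Z$ enlarged by $q$. These are at
most $4t$ balls, and their radii sum to at most $4qt+4t\cdot q=8qt$.
\end{proof}

\section{Four or more colors}\label{sec-more}

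For polynomial $f$, we imitate the structure of the examples of Lemma~\ref{lemma-exd}. We split an
arbitrary almost bipartite graph into levels such that near level $s$, odd cycles have length
$\Omega(2^s)$, and such that this level is covered by few balls of radius $s$. A single level could
be colored as in the theorem of Kierstead, Szemer\'edi and Trotter~\cite{kst} on small graphs of
large odd girth. We show that all the levels together need just one more color. The minimal
separating sets in the proof are adapted from Papasoglu's argument on Uryson
width~\cite{papasoglu}.

A set $W\subseteq V(G)$ is \emph{flat} if $G[N_1(W)]$ is bipartite.

\begin{observation}\label{obs-flat}
If $V(G)$ is a union of flat sets $W_0,\ldots,W_d$, then $G$ is $(d+2)$-colorable.
\end{observation}
\begin{proof}
Let $A_j$ be one side of a bipartition of $G[N_1(W_j)]$. Every vertex of $W_j\setminus A_j$ has all
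its neighbors in $A_j$. Hence, the complement of $A_0\cup\ldots\cup A_d$ is independent, and $V(G)$
is covered by $d+2$ independent sets.
\end{proof}

Recall also that in a graph with no odd cycle of length at most $2R+1$, every ball of radius $R$
induces a bipartite subgraph.

\begin{lemma}\label{lemma-more}
For every integer $d\ge 2$, there exists $c>0$ such that every $(cn^{1-1/d}/\log n)$-almost
bipartite graph $G$ is $(d+2)$-colorable.
\end{lemma}
\begin{proof}
Let $p=3(d+1)$ and $K=60d\cdot 2^{(2d+4)p}$, and let $c$ be sufficiently small in terms of $d$. We
can assume that $G$ is connected and not bipartite.

Choose edge-disjoint odd cycles greedily, each time taking a shortest odd cycle in the remaining
graph, until no odd cycle is left. For an integer $s$, let $Y_s$ be the union of the chosen cycles
of length at most $2^s$, let $T_s=V(Y_s)$, and let $G_s=G-E(Y_s)$. Then $G_{s+1}\subseteq G_s$, and
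$G_s$ has no odd cycle of length at most $2^s$. Let $s_0$ be the least $s$ with
$T_s\neq\emptyset$.

Let $s\ge s_0$ and $m=|T_s|\ge 3$. At most $\beta(Y_s)$ of the chosen cycles lie in $Y_s$, and so
$m\le 2^s\beta(Y_s)$. This gives $m^{1/d}\log m\le c2^s$. In particular $2^{s_0}\ge 1/c$, and thus
we can assume that $s_0$ is as large as we need in terms of $d$. If $m\ge 2^{s/2}$, then
$m^{1/d}\le 2c2^s/s$, and otherwise $m^{1/d}<2^{s/2}$. In both cases, the choice of $c$ ensures that
\begin{equation}\label{eq-size}
|T_s|<\Bigl(\frac{2^s}{Ks}\Bigr)^d.
\end{equation}

Define the \emph{level} of a vertex $v$ as
$$\lambda(v)=\min_{s\ge s_0}\bigl(s+\dist_G(v,T_s)\bigr).$$
The levels of adjacent vertices differ by at most one. The vertices of $T_s$ have level at most
$s$, and therefore
\begin{equation}\label{eq-edges}
\text{every edge with an end of level greater than $s$ belongs to $G_s$.}
\end{equation}
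If $\lambda(v)=s$, then $\dist_G(v,T_s)\le s$, because the sets $T_i$ increase with $i$. A shortest
path from $v$ to $T_s$ uses no edge of $Y_s$. Hence, we can choose $z(v)\in T_s$ at distance at
most $s$ from $v$ in $G_s$. A \emph{cell} is a non-empty set of the form
$\{v:\lambda(v)=s,\ z(v)=z\}$; we call $s$ its level and $z$ its \emph{center}. The cells partition
$V(G)$.

We construct sets of cells $\cS_0\supseteq\cS_1\supseteq\ldots\supseteq\cS_{d+1}$, where $\cS_0$
consists of all cells, so that the union $W_j$ of the cells in $\cS_j\setminus\cS_{j+1}$ is flat.
To measure the progress, let
$$\Gamma(s,j)=G_{s-(d+2-j)p}\qquad\text{and}\qquad\rho(s,j)=2^{s-(d+3+j)p},$$
and let $m_j(s)$ be the largest number of cells of level $s$ in $\cS_j$ whose centers lie in one
ball of radius $\rho(s,j)$ of $\Gamma(s,j)$. We have $m_0(s)\le|T_s|$. Furthermore,
$m_{j+1}(s)\le m_j(s)$, since the graph, the radius and the set of cells all shrink as $j$ grows.

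Suppose that $0\le j\le d$ and that $\cS_j$ is already defined. An integer $s$ \emph{rests} in
round $j$ if $\lfloor s/3\rfloor\equiv j\pmod{d+1}$. The other integers form intervals of $3d$
consecutive integers, which we call \emph{slabs}. All cells of $\cS_j$ whose level rests are kept
in $\cS_{j+1}$.

Consider a slab $\{a,\ldots,b\}$ such that the set $\cC$ of cells of $\cS_j$ with levels in this
slab is non-empty. Note that $b-a=p-4$ and $b\ge s_0$. Let $\Gamma=\Gamma(b,j)$, $\rho=\rho(a,j)$
and $w=2b+3$. As $s_0$ is large, $\rho\ge 2w$. Moreover, $G_{a-2}\subseteq\Gamma$, and $\Gamma$ has
no odd cycle of length at most $2^p\rho$. For $a\le s\le b$, we have
\begin{equation}\label{eq-nest}
\Gamma(s,j+1)\subseteq\Gamma\subseteq\Gamma(s,j)\qquad\text{and}\qquad
2\rho(s,j+1)\le\rho\le\rho(s,j).
\end{equation}

Two cells of $\cC$ are \emph{close} if their centers are at distance at most $w$ in $\Gamma$. The
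\emph{clusters} of a subset of $\cC$ are its connected components with respect to closeness. A set
$\cS\subseteq\cC$ is \emph{separating} if the centers of each cluster of $\cC\setminus\cS$ lie in a
ball of radius $\rho$ of $\Gamma$; for instance, $\cC$ is separating. Give each cell of $\cC$ of
level $s$ the weight $1/m_j(s)$, and let $\cS$ be a separating set of minimum weight. Of the cells
of $\cC$, we keep exactly those of $\cS$ in $\cS_{j+1}$. Doing this for every slab completes the
definition of $\cS_{j+1}$.

Let us check that $W_j$ is flat. Suppose that $u,v\in W_j$ are joined by a path of length at most
three. Consecutive slabs are separated by three resting integers, so the levels of $u$ and $v$ lie
in the same slab $\{a,\ldots,b\}$. All vertices of the path have level at least $a-1$, and by
(\ref{eq-edges}) the path is contained in $\Gamma$. The paths from $u$ to $z(u)$ and from $v$ to
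$z(v)$ are contained in $\Gamma$ as well, and so the cells of $u$ and $v$ are equal or close.
Consequently, each component of $G[N_1(W_j)]$ lies within distance one of the union of a single
cluster of $\cC\setminus\cS$ for some slab. By (\ref{eq-edges}), this component is a subgraph of
$\Gamma$, and it is contained in a ball of $\Gamma$ of radius $\rho+b+1\le2\rho$. Since
$4\rho+1\le 2^p\rho$, it is bipartite.

Next, we claim that if $s\ge s_0$ does not rest in round $j$, then
\begin{equation}\label{eq-drop}
m_{j+1}(s)\le \frac{Ks}{2^s}\,m_j(s).
\end{equation}
We can assume that $m_j(s)>0$, and we use the notation above for the slab containing $s$. Let $x$
be any vertex. By (\ref{eq-nest}), the cells of $\cC$ with centers at distance at most $\rho$ from
$x$ in $\Gamma$ have total weight at most $3d$, since each level contributes at most one. For
$1\le i\le\lfloor\rho/(2w)\rfloor$, let $\cA_i$ be the set of cells of $\cC$ for which this
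distance is greater than $\rho/2+(i-1)w$ and at most $\rho/2+iw$. There are at least $\rho/(4w)$ of
these sets, and so some $\cA_i$ has weight at most $12dw/\rho$. Let $\cI$ be the set of cells of
$\cC$ for which the distance is at most $\rho/2+(i-1)w$.

The set $(\cS\setminus\cI)\cup\cA_i$ is separating. Indeed, no cell of $\cI$ is close to a cell
outside of $\cI\cup\cA_i$, and thus each cluster of the complement of this set is contained either
in $\cI$ or in a cluster of $\cC\setminus\cS$. By the minimality of $\cS$, the weight of
$\cS\cap\cI$ is at most $12dw/\rho$. By (\ref{eq-nest}), the set $\cI$ contains every cell of $\cC$
whose center is at distance at most $\rho(s,j+1)$ from $x$ in $\Gamma(s,j+1)$. As $x$ was
arbitrary, $m_{j+1}(s)\le(12dw/\rho)\,m_j(s)$. Since $w\le 5s$ and $\rho\ge 2^{s-(2d+4)p}$, this
proves (\ref{eq-drop}).

Each level rests in exactly one of the rounds $0,\ldots,d$. By (\ref{eq-size}) and
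(\ref{eq-drop}), we have $m_{d+1}(s)\le|T_s|(Ks/2^s)^d<1$ for all $s\ge s_0$. Hence $\cS_{d+1}$ is
empty, the flat sets $W_0,\ldots,W_d$ cover $V(G)$, and Observation~\ref{obs-flat} applies.
\end{proof}

\section{The thresholds}\label{sec-main}

It remains to collect the lemmas.

\begin{proof}[Proof of Theorems~\ref{thm-three} and~\ref{thm-main}]
By compactness, a graph has a homomorphism to a given finite graph whenever all its finite
subgraphs do. Hence, it suffices to prove the parts (a) for finite graphs.
Theorem~\ref{thm-three} now follows from Lemma~\ref{lemma-hom}, applied to any labeling, and from
Lemma~\ref{lemma-ex3}. Theorem~\ref{thm-main} follows from Lemmas~\ref{lemma-more}
and~\ref{lemma-exd} with $d=k-2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-ehs}]
For (a), let $k=\lfloor\frac1{1-\gamma}\rfloor+3\ge 4$, and let $\alpha$ and $c$ be as in
Theorem~\ref{thm-main}. Since $\alpha>\gamma$, there exists $g$ such that
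$f(n)\le cn^\alpha/\log n$ for all $n\ge g$. Let $G$ be $f(n)$-almost bipartite. If $G$ contains
$\nu$ edge-disjoint odd cycles of length less than $g$, then by considering their union, we get
$\nu=O((g\nu)^\gamma)$. Hence $\nu$ is bounded in terms of $f$. Delete the vertices of a largest
family of such cycles. In the remaining graph, all subgraphs with fewer than $g$ vertices are
bipartite. Thus it is $(cn^\alpha/\log n)$-almost bipartite, and it is $k$-colorable by
Theorem~\ref{thm-main}(a).

For (b), let $C_d$ be the constant of Lemma~\ref{lemma-exd} for $d\ge 2$. Choose $g_d\ge 3$ so that
$C_dn^{1-1/d}\le 2^{-d}f(n)$ for all $n\ge g_d$, and let $H_d$ be the graph given by the lemma for
$g=g_d$. The disjoint union of $H_2,H_3,\ldots$ has infinite chromatic number. Let $H$ be its
subgraph with $n$ vertices. If $n<g_d$, then $H\cap H_d$ is bipartite, and otherwise
$\beta(H\cap H_d)\le 2^{-d}f(n)$. Summing over $d$, we conclude that $\beta(H)\le f(n)$.
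\end{proof}

\begin{thebibliography}{10}

\bibitem{bloom}
{\sc Bloom, T.~F.}
\newblock Erd\H{o}s problem \#74.
\newblock \url{https://www.erdosproblems.com/74}.

\bibitem{dl}
{\sc Dvo\v{r}\'ak, Z., and Lidick\'y, B.}
\newblock Fine structure of $4$-critical triangle-free graphs III. General surfaces.
\newblock arXiv:1505.07297, 2015.

\bibitem{ehs}
{\sc Erd\H{o}s, P., Hajnal, A., and Szemer\'edi, E.}
\newblock On almost bipartite large chromatic graphs.
\newblock {\em Ann. Discrete Math. 12\/} (1982), 117--123.

\bibitem{kst}
{\sc Kierstead, H.~A., Szemer\'edi, E., and Trotter, W.~T.}
\newblock On coloring graphs with locally small chromatic number.
\newblock {\em Combinatorica 4\/} (1984), 183--185.

\bibitem{kkp}
{\sc Kranakis, E., Krizanc, D., and Pelc, A.}
\newblock Hop-congestion trade-offs for high-speed networks.
\newblock {\em Internat. J. Found. Comput. Sci. 8\/} (1997), 117--126.

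\bibitem{matousek}
{\sc Matou\v{s}ek, J.}
\newblock {\em Using the Borsuk--Ulam Theorem}.
\newblock Springer, 2003.

\bibitem{papasoglu}
{\sc Papasoglu, P.}
\newblock Uryson width and volume.
\newblock {\em Geom. Funct. Anal. 30\/} (2020), 574--587.

\bibitem{rsv}
{\sc Reed, B., Smith, K., and Vetta, A.}
\newblock Finding odd cycle transversals.
\newblock {\em Oper. Res. Lett. 32\/} (2004), 299--301.

\bibitem{rodl}
{\sc R\"odl, V.}
\newblock Nearly bipartite graphs with large chromatic number.
\newblock {\em Combinatorica 2\/} (1982), 377--383.

\bibitem{youngs}
{\sc Youngs, D.~A.}
\newblock 4-chromatic projective graphs.
\newblock {\em J. Graph Theory 21\/} (1996), 219--227.

\end{thebibliography}

\end{document}
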